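\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,text={160mm,247mm},centering]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\cZ}{\mathcal Z}\newcommand{\cY}{\mathcal Y}\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}\newcommand{\cN}{\mathcal N}\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}\newcommand{\cD}{\mathcal D}\newcommand{\sK}{\mathsf K}
\newcommand{\up}{\uparrow}\newcommand{\dn}{\downarrow}
\newcommand{\av}[1]{\langle\!\langle#1\rangle\!\rangle}

\title{The Mott order parameter of the Hubbard chain\\ as an octagon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
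\maketitle

\begin{abstract}
We compute the overlap of the ground states of the half-filled Hubbard ring with opposite magnetic fluxes. For every $U>0$ its limit on long rings is a Fredholm determinant of a Bessel kernel. The overlap serves as the one-point function of the charge disorder operator, and at flux difference $\pi$ as the order parameter of the Mott insulator. There it coincides with the octagon of planar $\mathcal N=4$ gauge theory at coupling $g=1/U$. The result implies long-range order of the charge parity, with an explicit lower bound. The proof rests on a closed formula for the pairing of Bethe states on a half line, which emerges once a pseudospin rotation is inserted.
\end{abstract}

\section{Introduction}

The Bethe ansatz gives the spectrum of an integrable model, but it rarely gives an expectation value in closed form. Order parameters are the classic exception. Yang obtained the magnetization of the Ising model as a matrix element between two ground states \cite{Yang}. Baxter's staggered polarization of the six-vertex model \cite{Baxter} was later recovered in the same way from scalar products of Bethe vectors \cite{IKMT}. In this paper we compute a quantity of this kind for the one-dimensional Hubbard model.

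\medskip

The Hubbard chain was solved by Lieb and Wu \cite{LW}, see also \cite{Book}. Its R-matrix \cite{Shastry} is governed by centrally extended $\mathfrak{sl}(2|2)$, the symmetry of AdS/CFT worldsheet scattering \cite{Beisert}. Beisert, de Leeuw and Hecht embedded the q-deformation of this algebra in a quantum double \cite{BdLH}, and they named the computation of correlation functions as one aim of such constructions. Progress towards that aim has been slow because the Bethe ansatz is nested. Determinant formulas for scalar products are available for $\mathfrak{gl}(2)$ \cite{Slavnov} and $\mathfrak{gl}(2|1)$ \cite{HLPRS}, whereas for the Hubbard model even the norm formula was put forward as a conjecture \cite{GK}.

At half filling the chain is a Mott insulator. This phase has no local order parameter, and non-local ones were proposed in \cite{ST,MR}. In particular, Montorsi and Roncaglia argued from bosonization and numerics that the parity of the charge in a long interval orders for all $U>0$ \cite{MR}. To our knowledge no exact value of a Mott order parameter has been obtained.

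\medskip

Rotating the charge on a half line by an angle $\theta$ changes the phase of a single bond by $\theta$. On a ring, the expectation value of this rotation is therefore replaced by the overlap of two ground states whose fluxes differ by $\theta$. We prove that for the fluxes $\pm\theta/2$ the overlap tends to
\[
\det\bigl(1-\sin^2(\theta/2)\,\sK\bigr),
\]
where $\sK$ is an explicit matrix of Bessel integrals. At $\theta=\pi$ this function is known from an unrelated problem. It is the octagon \cite{Coronado,KPS,BK}, which describes four-point functions of heavy operators in planar $\mathcal N=4$ gauge theory.

Like the construction of a quantum double, our derivation starts from a pairing between two halves of an algebra, here the pairing of Bethe states on a half line. We do not use the universal R-matrix of \cite{BdLH}. The main observation is that the pairing takes a simple form after a rotation of the pseudospin. A spin rotation plays a similar role for the Heisenberg chain in \cite{KM}. We also use shuffle products with their vanishing conditions \cite{FO}, and the results of Korepin, Izergin and Slavnov on the Heisenberg chain \cite{Korepin,Izergin,Slavnov}.

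\medskip

Section~\ref{sec:frame} sets up the framework, and Section~\ref{sec:results} summarizes the results. We derive the half-line pairing in Section~\ref{sec:half} and the overlap on a finite ring in Section~\ref{sec:ring}. The thermodynamic limit is taken in Section~\ref{sec:limit}. Three longer proofs are given in the appendices.

\section{Bethe states as shuffle products}\label{sec:frame}

A function of one or two variables evaluated on finite sets stands for the product over their elements; for instance $(A-B)=\prod(a-b)$. We put
\begin{gather*}
h=\tfrac{i}{2}U,\qquad c=2h,\qquad f(a,b)=\frac{a-b-c}{a-b},\\
\Delta(A)=\prod_{i<j}(a_j-a_i),\qquad \tilde\Delta(A)=\prod_{i<j}(a_i-a_j),\qquad
\varpi(A)=\prod_{i<j}\bigl((a_i-a_j)^2-c^2\bigr).
\end{gather*}
A bar denotes the substitution $h\to-h$.

\subsection{The Hubbard chain}

\paragraph{Hamiltonian.}
For even $L\ge4$, $U>0$ and real flux $\phi$ let
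\begin{equation}
H_\phi=-\sum_{x=0}^{L-1}\sum_{\sigma}\bigl(a^\dagger_{x+1,\sigma}a_{x\sigma}+a^\dagger_{x\sigma}a_{x+1,\sigma}\bigr)
+U\sum_{x=0}^{L-1}(n_{x\up}-\tfrac12)(n_{x\dn}-\tfrac12),
\end{equation}
where $a_{L\sigma}=e^{i\phi}a_{0\sigma}$. Write $n_x=n_{x\up}+n_{x\dn}$. Let $\Omega_\phi$ be the normalized ground state with $L/2$ electrons of each spin.

It is unique up to a phase by Lieb's argument \cite{Lieb}. Indeed, after $a_{x\dn}\to(-1)^xa^\dagger_{x\dn}$ a state is a matrix $W$ on $\bigwedge^{L/2}\mathbb C^L$. Up to a constant, $H_\phi$ acts as $W\mapsto TW+WT-U\sum_xn_xWn_x$, where the hopping operator $T$ is Hermitian and $n_x$ is now the spinless occupation number. Lieb's proof uses only this form and the connectedness of the ring.

\paragraph{Pseudospin.}
The operator $\eta^+=\sum_x(-1)^xa^\dagger_{x\up}a^\dagger_{x\dn}$ and its adjoint $\eta^-$ generate the pseudospin algebra. The pseudospin rotation by $\pi$ that reverses the charge maps $H_\phi$ to $H_{-\phi}$. Between vectors of weight zero it has the same matrix elements as
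\[
R=e^{\eta^+}e^{-\eta^-},
\]
since both equal $(-1)^j$ on pseudospin $j$. Hence
\begin{equation}\label{eq:R}
|\langle\Omega_{-\phi}|\Omega_\phi\rangle|=|\langle\Omega_\phi|R|\Omega_\phi\rangle| .
\end{equation}

\paragraph{Bethe equations.}
We multiply the amplitude of an electron at $x$ by $(-i)^x$, which removes the sign from $\eta^\pm$. A Bethe state then depends on $N$ variables $y_j=-ie^{ik_j}$ and $M$ roots $w_\alpha$. Set
\[
u_j=y_j+y_j^{-1}=2\sin k_j,\quad Y(v)=\prod_j(v-u_j),\quad Q(v)=\prod_\alpha(v-w_\alpha),\quad
\Lambda(v)=\frac{Q(v+h)}{Q(v-h)} .
\]
With $\kappa=(-i)^Le^{i\phi}$, the charge and spin equations of Lieb and Wu read
\begin{equation}\label{eq:LW}
y_j^L=\kappa\,\Lambda(u_j),\qquad Y(w_\alpha+h)\,Q(w_\alpha-c)=-Y(w_\alpha-h)\,Q(w_\alpha+c).
\end{equation}
A solution is called real if all $k_j$ and $w_\alpha$ are real. With $\vartheta_n(x)=2\arctan(2x/nU)$, the counting functions are
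\[
Z_{\rm c}(k)=Lk+\sum_\alpha\vartheta_1(2\sin k-w_\alpha),\qquad
Z_{\rm s}(w)=\sum_j\vartheta_1(w-u_j)-\sum_\beta\vartheta_2(w-w_\beta).
\]
We shall need the quantities
\begin{equation}\label{eq:XG}
\begin{gathered}
X_j=\partial Z_{\rm c}(k_j),\qquad
G_{\alpha\beta}=\delta_{\alpha\beta}\,\partial Z_{\rm s}(w_\alpha)+\partial\vartheta_2(w_\alpha-w_\beta),\\
p(v,v')=U\,\mathfrak h(v)^{\mathsf T}G^{-1}\mathfrak h(v'),\qquad
\mathfrak h_\alpha(v)=\frac1{(v-w_\alpha)^2-h^2}.
\end{gathered}
\end{equation}

\subsection{Shuffle product}

\paragraph{Wave functions.}
Consider functions of finite sets $y$ and $w$ that are symmetric in each set. They form an associative algebra under
\begin{equation}\label{eq:shuffle}
(F*H)(y,w)=\sum F(y_<,w_<)\,H(y_>,w_>)\,
\frac{Y_>(w_<+h)\,Y_<(w_>-h)\,f(w_<,w_>)}{(y_>-y_<)} .
\end{equation}
The sum runs over all splittings of $y$ and $w$ into a left and a right part. Multiplication by $\tau=\prod y_j$ is an automorphism.

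Let $e_\up$ equal $1$ for $(N,M)=(1,0)$, let $e_\dn$ equal $1$ for $(N,M)=(1,1)$, and let both vanish otherwise. A direct calculation gives
\begin{equation}\label{eq:ext}
e_\up*e_\up=e_\dn*e_\dn=0,\qquad e_d:=e_\up*e_\dn=-e_\dn*e_\up=1-\frac1{y_1y_2}.
\end{equation}
Put $e_0=1$. The Lieb--Wu wave function \cite[Ch.~3]{Book}, with denominators cleared, has the components
\begin{equation}\label{eq:psi}
\Psi_{s_0s_1\dots s_{L-1}}=\Delta(y)\;e_{s_0}*\tau e_{s_1}*\dots*\tau^{L-1}e_{s_{L-1}},\qquad s_x\in\{0,\up,\dn,d\}.
\end{equation}
On the infinite line this expression solves the Schr\"odinger equation for all $y,w$. On the ring it does so when \eqref{eq:LW} holds.

\paragraph{Dual states.}
The bra has its own variables $z$, $u'=z+z^{-1}$, $w'$ and functions $Y'$, $e'_s$. Primes never denote derivatives. Its product is \eqref{eq:shuffle} with $h\to-h$. For a real solution, the bra with $z=1/y$ and $w'=w$ is the complex conjugate of the ket. Functions of both sets of variables are multiplied in both at once, and then $\tau=\prod y\prod z$.

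\paragraph{Cyclicity.}
Suppose that the spin equations hold. Move a block of electrons and roots from the left part to the right part, and the complement the other way. Then the numerator in \eqref{eq:shuffle} is multiplied by $\prod\Lambda(u)^{-1}$, taken over the electrons of the block. For the bra the factor is $\prod\Lambda(u')$. Set $\tilde\tau=\prod(y^L/\kappa)\prod(\kappa z^L)$. At $z=1/y$, $w'=w$ and on a solution of \eqref{eq:LW}, it follows that
\begin{equation}\label{eq:cyc}
F*\tilde\tau H=H*F
\end{equation}
whenever $H$ involves even numbers of ket and of bra electrons.

\subsection{Heisenberg chain and Pfaffians}

\paragraph{Spin states.}
If the order of the electrons is kept fixed and the factors $y_>-y_<$ are dropped, the products of $e_\up$ and $e_\dn$ are the components of the Bethe vector $|\Phi\rangle$ of the Heisenberg chain with inhomogeneities $u_j$. We call the $u_j$ sites in this context. Exchanging adjacent sites $v,v'$ acts on $|\Phi\rangle$ by
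\begin{equation}\label{eq:exch}
\check R(v-v')=1-\frac{2(v-v')}{v-v'+c}\,\mathsf P,
\end{equation}
where $\mathsf P$ projects on their singlet. It acts on the dual vector $\langle\Phi'|$ by the inverse.

For functions of the roots alone define
\[
(F\circ H)(w|w')=\sum F(w_<|w'_<)\,H(w_>|w'_>)\,f(w_<,w_>)\,f(w'_>,w'_<).
\]
For $|A|=|B|=j$, Izergin's determinant \cite{Izergin} is
\[
K(A|B)=\frac{(A-B-c)}{(-c)^j\,\Delta(A)\tilde\Delta(B)}\,\det\frac1{(a-b)(a-b-c)},
\]
and we put $\cK=K(w|w')\,Y(w+h)\,Y'(w'-h)$. We use three known facts.

\begin{itemize}
\item For $Y=Y'$ one has $\langle\Phi'|\Phi\rangle=\cK\circ\bar\cK$ \cite{Korepin}. In particular $K\circ\bar K=\bar K\circ K=1$.
\item On a real solution of the spin equations with distinct roots, $\langle\Phi'|\Phi\rangle$ is a nonzero multiple of $\det G$ \cite{Korepin}.
\item For $|A_1|+|A_2|=|B|=j$, Slavnov's summation formula \cite{Slavnov} states
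\begin{equation}\label{eq:slav}
\sum_{B=B_1\sqcup B_2}K(A_1|B_1)\bar K(A_2|B_2)f(B_1,B_2)
=\frac{\det\mathsf S}{(-c)^jf(A_1,A_2)\,\Delta(A_1\cup A_2)\tilde\Delta(B)} .
\end{equation}
The entries are $\mathsf S_{ab}=\pm(a-B\mp c)/\bigl((a-b)(a-b\mp c)\bigr)$, with the upper sign for $a\in A_1$ and the lower sign for $a\in A_2$.
\end{itemize}

\paragraph{Gaussian functions.}
Call a function on the even subsets $I$ of an ordered set \emph{Gaussian} if it is a multiple of $\Pf\mathcal A_I$ for an antisymmetric matrix $\mathcal A$, or a limit of such functions. Gaussian Grassmann integration gives two standard facts. If $\mathfrak f$ is Gaussian, then so is $I\mapsto\sum_E\mathfrak f(E)\Pf\mathcal A_{I\cup E}$. Moreover,
\begin{equation}\label{eq:minor}
\Bigl(\sum_I\Pf\mathcal A_I\Pf\mathcal B_I\Bigr)^2=\det(1-\mathcal A\mathcal B).
\end{equation}

For points $v_i$ with charges $\epsilon_i=\pm1$ let $C(I)=\prod_{i<j}(v_i-v_j)^{\epsilon_i\epsilon_j}$. Let $\cM_0$ have the entries $1/(v_i-v_j)$ for opposite charges and $0$ for equal charges. By Cauchy's identity, $\Pf(\cM_0)_I$ equals $C(I)$ if $I$ is neutral and vanishes otherwise.

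\section{Overview of the results}\label{sec:results}

This section contains the statements only. The proofs follow in Sections~\ref{sec:half}--\ref{sec:limit}.

\subsection{The order parameter}

For odd positive integers $m,n$ define
\begin{equation}\label{eq:K}
\sK_{mn}=2\sqrt{mn}\int_0^\infty\frac{ds}{s}\,\frac{J_m(2s)\,J_n(2s)}{\cosh^2(Us/2)},\qquad
F(\theta)=\det\bigl(1-\sin^2(\theta/2)\,\sK\bigr).
\end{equation}
The functions $\sqrt{2m/s}\,J_m(2s)$ with odd $m$ are orthonormal on the half line. Hence $\sK$ is a compression of multiplication by $\cosh^{-2}(Us/2)$. It has finite trace and eigenvalues in $(0,1)$, so $F(\theta)>0$.

\begin{theorem}\label{thm:main}
For every $U>0$ and every real $\theta$, as $L\to\infty$ through even integers,
\[
\bigl|\langle\Omega_{-\theta/2}|\Omega_{\theta/2}\rangle\bigr|\longrightarrow F(\theta).
\]
\end{theorem}

\begin{cor}\label{cor:lro}
Let $O(r)$ be any pointwise limit, along a sequence $L\to\infty$, of the string correlator
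$\langle\Omega_{\theta/2}|\exp\bigl(i\theta\sum_{x=0}^{r-1}(n_x-1)\bigr)|\Omega_{\theta/2}\rangle$. Then
\[
\lim_{\ell\to\infty}\frac1\ell\sum_{r=1}^{\ell}O(r)\ \ge\ F(\theta)^2>0 .
\]
In particular, for $\theta=\pi$ the charge parity has long-range order at every $U>0$.
\end{cor}

\subsection{The finite ring}

The theorem comes from an exact formula for Bethe eigenstates. Let $\Pi_{jl}=|y_j-y_l|^2/(u_j-u_l)$ and $\Pi_{jj}=0$. Define antisymmetric matrices on $\mathbb C^N\otimes\mathbb C^2$ by
\begin{align}
\cM_{jl}&=p(u_j,u_l)\left[-(u_j-u_l)\begin{pmatrix}1&1\\1&1\end{pmatrix}+c\begin{pmatrix}0&1\\-1&0\end{pmatrix}\right],\label{eq:M}\\
\cD(t)_{jl}&=-\frac{\Pi_{jl}}{X_jX_l}\begin{pmatrix}t&-1\\-1&t^{-1}\end{pmatrix}
+\delta_{jl}\,\frac{y_j^{-1}-y_j}{X_j}\begin{pmatrix}0&1\\-1&0\end{pmatrix}.\label{eq:D}
\end{align}

\begin{prop}\label{prop:finite}
Consider a real solution of \eqref{eq:LW} with distinct $u_j$, distinct $w_\alpha$, all $X_j\ne0$ and $\det G\neq0$. With $\nu=\langle\Phi'|\Phi\rangle\prod_jX_j\ne0$,
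\[
\langle\Psi|R|\Psi\rangle^2=\nu^2\det\bigl(1-\cD(e^{-2i\phi})\cM\bigr),\qquad
\langle\Psi|\Psi\rangle^2=\nu^2\det\bigl(1-\cD(1)\cM\bigr).
\]
\end{prop}

\subsection{Special features}

\paragraph{The octagon.}
The matrix \eqref{eq:K} is similar to the one in \cite[eqs.~(2.11)--(2.13)]{BK} at the symmetric point, where both cross-ratio variables equal $-1$, with $g=1/U$. Thus $F(\pi)$ is the octagon at that point. Its expansion \cite[eq.~(3.10)]{BK} becomes
\[
F(\pi)=1-\frac{8\log2}{U^2}+\frac{36\,\zeta(3)}{U^4}-\frac{450\,\zeta(5)}{U^6}+\dots
\]
The first correction is easily understood. A given bond is a singlet with probability $\log 2$, and a singlet turns into a doubly occupied and an empty site with probability $4/U^2$. The large-$g$ behaviour found in \cite{BK} reads $\log F(\pi)\sim-\pi/U$. So $F(\pi)^2$ vanishes at the same exponential rate as the Lieb--Wu gap.

\paragraph{Counting statistics.}
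If $\lambda_n$ are the eigenvalues of $\sK$, then $F(\theta)=\prod_n(1-\lambda_n\sin^2(\theta/2))$. This is the characteristic function of a sum of independent variables with values $0,\pm1$, where each of $\pm1$ has probability $\lambda_n/4$. A law of this form is familiar from free-fermion insulators. Here it appears at arbitrary interaction strength.

\section{The pairing on a half line}\label{sec:half}

\subsection{Closed formula}

The operator $R$ is a product over the lattice. Its matrix elements at one position are encoded in $1+\gamma$, where
\[
\gamma=e_\up e'_\up+e_\dn e'_\dn+e'_d-e_d .
\]
The term $e_de'_d$ is absent, and \eqref{eq:ext} gives $\gamma*\gamma=0$. This nilpotency singles out $R$.

Define the half-line pairing $\cZ$ by the recursion $\cZ=(1+\gamma)*\tau\cZ$, with value $1$ on empty sets. It is a rational function supported on $N-2M=N'-2M'$, and we write
\[
n=\tfrac12(N+N'),\qquad m=\tfrac12(N-N')=M-M'.
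\]
Since $(1+\gamma)*(1-\gamma)=1$, the recursion is solved by either of the products
\begin{equation}\label{eq:two}
\cZ=(1+\gamma)*(1+\tau\gamma)*\cdots=(1-\tau^{-1}\gamma)*(1-\tau^{-2}\gamma)*\cdots .
\end{equation}
They converge for small and for large $y,z$, respectively. Reversing the order of products of $\gamma$ amounts to $h\to-h$. The second product therefore gives
\begin{equation}\label{eq:inv}
\cZ^{-1}=(-1)^n\bar\cZ .
\end{equation}

Introduce
\begin{equation}\label{eq:blocks}
\begin{aligned}
\cY&=\frac{\prod y^{-m}\prod z^{m}}{\prod_{j,l}(1-y_jz_l)},\qquad\qquad
\cN=K(w+c|w')\,Y(w+h)\,Y'(w'-h),\\
\cC&=\frac{(-1)^{|w'|}\,\varpi(w)\,\varpi(w')}{(w-w')(w-w'+c)}\;Y'(w+h)\,Y(w'-h),
\end{aligned}
\end{equation}
where $\cC$ is supported on $|w|-|w'|=m$.

\begin{prop}\label{prop:half}
$\cZ=\cY\cdot(\cN\circ\cC\circ\bar\cK)$.
\end{prop}

The proof is in Appendix~\ref{app:half}. The second factor depends on $y,z$ only through $u,u'$. If a site is common to ket and bra, it splits off on the right of this factor and contributes the identity on its spin (Lemma~\ref{lem:expl}).

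\subsection{Closing the ring}

For $N=N'$ and a parameter $t$ define
\begin{equation}\label{eq:S}
\cS(t)=\Delta(y)\Delta(z)\;\cZ*\bigl(t^{-m}\tilde\tau\cZ^{-1}\bigr),
\end{equation}
where $m$ refers to the right factor.

\begin{lemma}\label{lem:ring}
$\cS(t)$ is a Laurent polynomial in $y,z$ and a polynomial in $w,w'$. On a real solution of \eqref{eq:LW}, with $z=1/y$ and $w'=w$,
\[
\cS(e^{-2i\phi})=\langle\Psi|R|\Psi\rangle,\qquad \cS(1)=\langle\Psi|\Psi\rangle .
\]
\end{lemma}

\begin{proof}
For $t=\kappa^{-2}=e^{-2i\phi}$ the shuffle product in \eqref{eq:S} is $\cZ*\tau^L\cZ^{-1}=(1+\gamma)*\dots*(1+\tau^{L-1}\gamma)$. This gives the first equality.

Let $D=-1/(y_1y_2)$, supported on $(N,M)=(2,1)$. Then $D-\tau D=e_d$. The sums over electrons in \eqref{eq:shuffle} are divided differences, and they give
\[
D*e_\up=e_\up*D=\frac1{y_1y_2y_3},\qquad D*e_\dn=e_\dn*D=\frac{\varpi(w)}{y_1y_2y_3}.
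\]
So $D$ commutes with every $e_s$. Let $D'$ be the analogous function for the bra, $W=\exp_*(D'-D)$ and $g=\sum_se_se'_s$. Then
\[
W*g*\tau W^{-1}=g*(1-e_d)*(1+e'_d)=1+\gamma .
\]
Hence $\cZ=W*Z$, where $Z=g*\tau Z$ is supported on $m=0$. It follows that
\[
\cS(t)=\Delta(y)\Delta(z)\;W*\bigl(g*\tau g*\dots*\tau^{L-1}g\bigr)*\bigl(t^{-m}\tilde\tau W^{-1}\bigr),
\]
which is a Laurent polynomial. The middle factor is the plain scalar product. For $t=1$, \eqref{eq:cyc} moves the last factor to the left, where it cancels $W$.
\end{proof}

\section{The overlap on a finite ring}\label{sec:ring}

Throughout this section the bra is a solution as in Proposition~\ref{prop:finite}. The ket has the same $N$ and $M$, but it is arbitrary until we let it approach the bra.

\subsection{Separation of charge and spin}

Give the ket electrons charge $+1$ and the bra electrons charge $-1$. We write $u_i$ for the site of an electron of either kind. Let $I$ be the even set of electrons in the left factor of \eqref{eq:S}. From now on $2m$ is the total charge of $I$. Proposition~\ref{prop:half} and \eqref{eq:inv} give
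\begin{equation}\label{eq:split}
\cS(t)=\sum_I\mu(I)\,T(I),\qquad
\mu(I)=(-1)^{N-|I|/2}\,t^m\,\frac{\Delta(y)\Delta(z)\,\cY(I)\,\cY(I^c)\,\tilde\tau(I^c)}{(y_{I^c}-y_I)(z_{I^c}-z_I)} .
\end{equation}
The spin factor $T(I)$ is a product of six blocks. The two middle ones carry the same factors of $Y$ and $Y'$, so they cancel by $\bar K\circ K=1$. What remains is
\begin{equation}\label{eq:T}
T(I)=\cN\circ\cC_1\circ\cC_2\circ\bar\cN .
\end{equation}
Here $\cN$ and $\bar\cN$ contain the full polynomials $Y,Y'$. The block $\cC_1$ is $\cC$ with its last two factors replaced by $P(w+h)\tilde P(w'-h)$. The block $\cC_2$ is $\bar\cC$, supported on $|w|-|w'|=-m$, with its last two factors replaced by $\tilde P(w-h)P(w'+h)$. We have set
\[
P=Y/\pi_I,\qquad \tilde P=Y'\pi_I,\qquad \pi_I(v)=\prod_{i\in I}(v-u_i)^{\epsilon_i}.
\]

Formula \eqref{eq:T} makes sense for any even set $I$ of charged points, whether or not they are sites. It has no poles at $w_\alpha-w'_\beta=0,\pm c$. Indeed, the cancellation of residues in Lemma~\ref{lem:expl} applies between neighbouring blocks of \eqref{eq:T} and uses only $P\tilde P=YY'$.

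\begin{lemma}\label{lem:wick}
The function $I\mapsto C(I)\,T(I)$ is Gaussian.
\end{lemma}

The proof is in Appendix~\ref{app:wick}. It uses the spin equations for the bra.

\subsection{The spin factor}

By Lemma~\ref{lem:wick} it suffices to know $T$ on two points. Their charges are shown as superscripts.

\begin{lemma}\label{lem:two}
For $Y=Y'$ and $w=w'$ one has $T(\emptyset)=\langle\Phi'|\Phi\rangle$ and
\begin{align*}
T(v^\pm,v'^\pm)/T(\emptyset)&=-\bigl(\Lambda(v)\Lambda(v')\bigr)^{\pm1}\,p(v,v'),\\
T(v^+,v'^-)/T(\emptyset)&=\frac{\Lambda(v)}{\Lambda(v')}\Bigl(1-(v-v')(v-v'-c)\,p(v,v')\Bigr).
\end{align*}
\end{lemma}

\begin{proof}
Common sites contribute the identity, which gives $T(\emptyset)$. Both sides of the other formulas depend on $Y$ only through its values and first derivatives at the points $w_\alpha\pm h$. We may therefore replace $Y$ by a polynomial with the same data that has $v,v'$ among its zeros. So assume that $v,v'$ are sites. Let $\langle\mathsf P\rangle$ be the expectation of their singlet projector when they are adjacent, and put $\tilde p=2\langle\mathsf P\rangle/((v-v')^2-c^2)$.

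For $I=\{v^+,v'^+\}$, \eqref{eq:blocks} pairs the two ket sites at the left end with one root, with coefficient $1$. It pairs the two bra sites at the right end with one root, with coefficient $-1$. By cyclicity, moving the latter block to the left gives the factor $\Lambda(v)\Lambda(v')$. The two-site ket and bra with one root have the singlet components $(v-v'\pm c)/\sqrt2$. Thus the ratio is $-\Lambda(v)\Lambda(v')\tilde p$. Two negative charges are treated in the same way.

For $I=\{v^+,v'^-\}$, the ket site $v$ is identified with the bra site $v'$ at the left end, and the ket site $v'$ with the bra site $v$ at the right end. Moving the right end to the left gives $\Lambda(v)/\Lambda(v')$. Ket and bra then differ by the exchange of two adjacent sites. By \eqref{eq:exch} this gives the factor $1-(v-v')(v-v'-c)\tilde p$.

It remains to show that $\tilde p=p$. We use a Hellmann--Feynman argument, as in \cite{Pozsgay}. Put $v,v'$ first and move $v$ through the whole chain by \eqref{eq:exch}. By cyclicity, $|\Phi\rangle$ and $\langle\Phi'|$ are eigenvectors of the resulting operator with eigenvalue $\Lambda(v)^{-1}$. Only its first factor depends on $v'$, so
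\[
-\partial_{v'}\log\Lambda(v)=\langle\check R^{-1}\partial_{v'}\check R\rangle=-c\,\tilde p .
\]
On the other hand $\partial_{v'}\log\Lambda(v)=c\,\mathfrak h(v)^{\mathsf T}\partial_{v'}w$, and the spin equations give $G\,\partial_{v'}w=U\mathfrak h(v')$.
\end{proof}

\subsection{The sum over electrons}

We now prove Proposition~\ref{prop:finite}. Set $w=w'$ and let $y$ be generic and close to $1/z$. Put $\Lambda_I=\prod_{i\in I}\Lambda(u_i)^{\epsilon_i}$. By Lemma~\ref{lem:wick},
\[
C(I)\,T(I)=T(\emptyset)\,\Lambda_I\,\Pf(\cM_0+\cM_1)_I
\]
for some matrix $\cM_1$. By Lemma~\ref{lem:two}, $\cM_1$ tends to \eqref{eq:M} as $y\to1/z$. For the entry between the $j$-th ket and the $j$-th bra electron we use here that $T(v^+,v'^-)$ is holomorphic and equals $T(\emptyset)$ at $v=v'$.

\paragraph{Gaussian structure.}
Let $\zeta_i$ be the variable $y$ or $z$ of the electron $i$. Up to a constant and to factors for single elements of $I$, the weight $\mu(I)$ is a product over pairs in $I$. The pair factor is $-(\zeta_i-\zeta_j)^2/\zeta_i\zeta_j$ for equal charges and $\zeta_i\zeta_j/(1-\zeta_i\zeta_j)^2$ for opposite charges. Now $u_i-u_j=-(\zeta_i-\zeta_j)(1-\zeta_i\zeta_j)/\zeta_i\zeta_j$. Hence, up to factors of the same kind,
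\[
\frac{\mu(I)\Lambda_I}{C(I)}\;\propto\;\prod_{i<j}\frac{\zeta_i-\zeta_j}{1-\zeta_i\zeta_j}.
\]
The sign from the pairs of opposite charge is $-1$ for each ket electron in $I$, because $|I|$ is even. By Schur's Pfaffian identity the function $\mu\Lambda_I/C$ is Gaussian; call its matrix $\mathcal V$.

Write $\av{F}=\sum_I\mu(I)\Lambda_IF(I)$. Then \eqref{eq:minor} gives
\begin{equation}\label{eq:det}
\cS(t)^2=T(\emptyset)^2\,\av{\delta_{m,0}}^2\,\det(1-\cD\cM_1),\qquad \cD=(1-\mathcal V\cM_0)^{-1}\mathcal V .
\end{equation}
The matrix $\cD$ governs first variations: a change $\delta\cM$ of $\cM_0$ changes $\log\av{\Pf\cM_0/C}$ by $\sum_{i<j}\cD_{ij}\,\delta\cM_{ij}$. We determine $\cD$ by inserting two test points $a,b$ into $\Pf\cM_0$. Expansion along their two rows expresses the insertion as such a variation. Put $E_j=1/((u_j-a)(u_j-b))$ and $r_j=y_j^L/\kappa\Lambda(u_j)$.

\paragraph{Test points of opposite charge.}
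The insertion is $F=\delta_{m,0}\prod_I\varphi(u_i)^{\epsilon_i}$ with $\varphi(u)=(u-b)/(u-a)$. It corresponds to $\delta\cM^{+-}(u,u')=(b-a)/((u-a)(u'-b))$. Cauchy's identity and Laplace expansion give
\begin{equation}\label{eq:lap}
\av{F}=\prod_j\frac{\Lambda(u_j)}{\Lambda(u'_j)}\;\det\frac{\varphi(u_j)/\varphi(u'_l)-r_j}{1-y_jz_l}.
\end{equation}
As $y\to1/z$ the prefactor tends to $1$, and the matrix tends to $X_j\delta_{jl}+(y_j^{-1}-y_l)\,\delta\cM^{+-}(u_j,u_l)$. In particular $\av{\delta_{m,0}}\to\prod X_j$. The second term of the matrix has rank two, so
\[
\frac{\av F}{\av{\delta_{m,0}}}\to1+\sum_j\frac{y_j^{-1}-y_j}{X_j}\,\delta\cM^{+-}(u_j,u_j)
+(b-a)^2\sum_{j<l}\frac{|y_j-y_l|^2E_jE_l}{X_jX_l}.
\]
The last term equals $\sum_{j,l}\Pi_{jl}\,\delta\cM^{+-}(u_j,u_l)/X_jX_l$.

\paragraph{Test points of equal charge.}
The insertion is $F=\delta_{m,1}\prod_I\varphi(u_i)^{\epsilon_i}$ with $\varphi(u_j)=E_j$. It corresponds to $\delta\cM^{++}_{jl}=(u_j-u_l)E_jE_l$. For $m=1$, Cauchy's identity reads
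\[
\Delta(y)\Delta(z)\,\cY=\det\bigl(y_j^{-1},\ 1,\ (1-y_jz_l)^{-1}\bigr),
\]
and for $m=-1$ its transpose holds. Hence $\av F$ is $-t$ times the expression \eqref{eq:lap}, with the matrix bordered by the columns $E_j/y_j,\,E_j$ and the rows $1/z_l,\,1$. In the limit the matrix becomes $X_j\delta_{jl}+E_j(y_l-y_j^{-1})(u_j+u_l-a-b)$. The second term can be removed by row and column operations with the border. Therefore
\[
\frac{\av F}{\av{\delta_{m,0}}}\to-t\sum_{j<l}\frac{|y_j-y_l|^2E_jE_l}{X_jX_l}
=-t\sum_{j<l}\frac{\Pi_{jl}\,\delta\cM^{++}_{jl}}{X_jX_l}.
\]
Exchanging ket and bra gives the block with two negative charges, with $t^{-1}$ in place of $t$.

\medskip

Since the $u_j$ are distinct, these variations span all antisymmetric matrices. So $\cD$ converges to \eqref{eq:D}. Proposition~\ref{prop:finite} now follows from \eqref{eq:det} and Lemma~\ref{lem:ring}.\qed

\section{Thermodynamic limit}\label{sec:limit}

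From now on $N=L=2M$. Fix $\varepsilon_0>0$ and let $\varepsilon=2/U$ range over $[0,\varepsilon_0]$. In terms of the rescaled roots $\varepsilon w_\alpha$ the Bethe equations are regular at $\varepsilon=0$. Call a real solution \emph{regular} if $w_1<\dots<w_M$, if $\partial Z_{\rm c}\ge0$ everywhere, and if
\begin{equation}\label{eq:log}
Z_{\rm c}(k_j)=\phi+2\pi\bigl(j+\tfrac12M\bigr),\qquad Z_{\rm s}(w_\alpha)=2\pi\bigl(\alpha-\tfrac12(M+1)\bigr).
\end{equation}

\begin{prop}\label{prop:roots}
Take any sequence of regular solutions with $L\to\infty$, convergent $\varepsilon$ and arbitrary $\phi$. For large $L$ the matrix $G$ is positive definite and $\partial Z_{\rm c}>0$. The measure $\sum_j\delta_{k_j}/X_j$ converges weakly to $dk/2\pi$ on the circle. Locally uniformly for $|\mathrm{Im}\,v|,|\mathrm{Im}\,v'|<1/\varepsilon_0$,
\begin{equation}\label{eq:plim}
p(v,v')\to\frac2U\int_0^\infty\frac{\cos s(v-v')}{1+e^{Us}}\,ds ,
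\end{equation}
where $U$ is the limiting coupling. If $\varepsilon\to0$, then $p=O(\varepsilon^2)$.
\end{prop}

The proof is in Appendix~\ref{app:roots}.

\subsection{The determinant}

\begin{lemma}\label{lem:lim}
Along such a sequence, $\det(1-\cD(e^{-i\theta})\cM)\to F(\theta)^2$, where $F=1$ if $\varepsilon\to0$. The Jacobian of \eqref{eq:log}, divided by $\det G\prod X_j$, tends to $1$.
\end{lemma}

\begin{proof}
Expand the kernel of $\cM$ in the Chebyshev polynomials $T_0=1$ and $T_n(u)=y^n+y^{-n}$. By Proposition~\ref{prop:roots} the coefficients converge, and they decay exponentially in $m+n$, uniformly in $L$. The determinant can be computed in this basis, with $\cD$ replaced by $\sum_{j,l}T_m(u_j)\cD_{jl}T_n(u_l)$. By antisymmetry the pole of $\Pi$ enters these sums only through divided differences. They are therefore $O((1+m+n)^2)$, and they remain defined and continuous when some $u_j$ coincide. So we may pass to the limit entry by entry.

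The second term of \eqref{eq:D} tends to zero, because $y^{-1}-y$ is odd under $y\to1/y$. The same argument applies to the normalized Jacobian, which by Schur's complement formula equals $\det\bigl(\delta_{jl}-2U\cos k_l\,p(u_j,u_l)/X_l\bigr)$.

In the first term of \eqref{eq:D}, averaging over $y\to1/y$ replaces $|y-y'|^2$ by $\frac12(4-uu')$. The resulting integral is elementary, and $\Pi$ becomes the matrix
\[
\bar\Pi_{mn}=\delta_{m,n+1}-\delta_{m+1,n},\qquad m,n\ge0 .
\]
The $2\times2$ matrix in this term is $\xi\xi^{\mathsf T}$ with $\xi=(t^{1/2},-t^{-1/2})$. Moreover $\xi^{\mathsf T}\cM\xi=-\lambda\,(v-v')\,p$ with $\lambda=t+t^{-1}-2=-4\sin^2(\theta/2)$. The limit is thus $\det(1-\lambda\bar\Pi\mathsf A)$, where $\mathsf A$ is the matrix of Chebyshev coefficients of
\[
(v-v')\,p(v,v')=\frac12\int_0^\infty\frac{\sin s(v-v')}{\cosh^2(Us/2)}\,ds .
\]

Now use $e^{isv}=\sum_ni^nJ_n(2s)T_n(v)$. Both $\bar\Pi$ and $\mathsf A$ connect only odd with even indices. For odd $m$ and even $n$,
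\[
\mathsf A_{mn}=\frac{(-1)^{(m+n-1)/2}}2\int_0^\infty\frac{J_m(2s)J_n(2s)}{\cosh^2(Us/2)}\,ds .
\]
So the limit is the square of $\det\bigl(\delta_{mn}+\lambda(\mathsf A_{m,n-1}-\mathsf A_{m,n+1})\bigr)$, taken over odd $m,n$. Since $J_{n-1}(2s)+J_{n+1}(2s)=nJ_n(2s)/s$, this matrix is similar to $1+\lambda\sK/4$.
\end{proof}

\subsection{The ground state}

We must still show that a regular solution exists and gives $\Omega_\phi$. We follow the continuation strategy of \cite{LW2}, see also \cite{Goldbaum}.

By Proposition~\ref{prop:roots} and Lemma~\ref{lem:lim} there is an $L_0$ with the following property. For $L\ge L_0$, every regular solution with $\varepsilon\le\varepsilon_0$ has $\partial Z_{\rm c}>0$, $G>0$, a nonzero Jacobian and $\det(1-\cD(1)\cM)\ne0$. Fix such an $L$.

\paragraph{Existence.}
Regular solutions persist under small changes of $(\varepsilon,\phi)$ by the implicit function theorem. They also form a compact set over any compact set of parameters. Indeed, rescaled roots cannot collide because their quantum numbers differ. If exactly $q\ge1$ of them tended to $+\infty$, the sum of their equations would give $q(M+q)=q(M-q)$, which is false; the case $-\infty$ is the same. The regular solutions therefore form a covering of $[0,\varepsilon_0]\times\mathbb R$.

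At $\varepsilon=0$ the spin equations are those of the homogeneous Heisenberg ring. By Yang and Yang \cite{YY}, its ground state is a Bethe vector with $L/2$ distinct real roots. These roots give a regular solution, as shown at the end of Appendix~\ref{app:roots}. Continuing it, we obtain an analytic family of regular solutions for all $(\varepsilon,\phi)$.

\paragraph{Identification.}
By \eqref{eq:log}, each sum $k_j+k_l$ is an unbounded analytic function of $\phi$. So for $\varepsilon>0$ the $u_j$ are distinct for all $\phi$ outside a discrete set. Proposition~\ref{prop:finite}, written in the Chebyshev basis, then holds for all $\phi$ by continuity. In particular $\Psi\ne0$.

As $\varepsilon\to0$, the rescaled vector $\Psi$ tends to $\Delta(y)$ times the Heisenberg ground state on the singly occupied configurations. By degenerate perturbation theory, $\Omega_\phi$ has the same limit up to normalization. Hence $\Psi\propto\Omega_\phi$ for small $\varepsilon$. The ground state is never degenerate, so this persists for all $\varepsilon\le\varepsilon_0$.

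\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\varepsilon_0=2/U$ and $\phi=\theta/2$. Combine \eqref{eq:R}, Proposition~\ref{prop:finite} and Lemma~\ref{lem:lim}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lro}]
Let $\mathsf T$ be the periodic shift and $\mathsf T_\phi=e^{-i\phi(n_0-1)}\mathsf T$. This unitary commutes with $H_\phi$, and $\mathsf T_\phi^L=1$ at half filling. Its eigenvalue $\omega$ on $\Omega_\phi$ is a root of unity that depends continuously on $\phi$, so it is constant.

For $\phi=\theta/2$ the string operator equals $\mathsf T_{-\phi}^r\mathsf T_\phi^{-r}$. Its expectation value is thus the $r$-th Fourier coefficient of the spectral measure of $\mathsf T_{-\phi}/\omega$ in the state $\Omega_\phi$. This measure has an atom at $1$ of mass at least $|\langle\Omega_{-\phi}|\Omega_\phi\rangle|^2$. Any weak limit has an atom at $1$ of mass at least $F(\theta)^2$, and that mass is the mean value of $O(r)$.
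\end{proof}

\section{Conclusions and discussion}

We have obtained the charge disorder parameter of the half-filled Hubbard chain in closed form for all $U>0$. Two facts made this possible. The half-line pairing, twisted by $R$, splits into a Cauchy factor and a spin factor. And each of these factors obeys Wick's theorem on the ring.

Two natural statements are not proved here. We expect equality in Corollary~\ref{cor:lro}, but this requires a clustering property of the infinite-volume state. We also expect the overlap for arbitrary fluxes $\phi,\phi'$ to tend to $F(\phi-\phi')$. Our proof covers opposite fluxes, where the overlap is an expectation value in a single Bethe state.

The Hubbard model is known to reproduce the low orders of the spectral problem of $\mathcal N=4$ gauge theory \cite{RSS}. The identity with the octagon is of a different kind, since it holds at every coupling. We derived it by computation. It would be interesting to explain it from the common $\mathfrak{sl}(2|2)$ structure, for instance by relating Proposition~\ref{prop:half} to the Hopf pairing of an affine version of the double in \cite{BdLH}.

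\appendix

\section{Proof of the half-line formula}\label{app:half}

Call a symmetric polynomial in $w$ \emph{admissible} if it has degree less than $N$ in each root and vanishes whenever two roots equal $u_j+h$ and $u_j-h$ for some $j$. Its \emph{frozen values} are its values at $w=u_J+h$, where $J$ is a set of $M$ sites. For the bra, replace $h$ by $-h$. Shuffle products preserve admissibility, because the numerator of \eqref{eq:shuffle} vanishes whenever the two roots are separated.

\begin{lemma}\label{lem:frozen}
An admissible polynomial whose frozen values all vanish is zero. If its coefficients are Laurent polynomials in $y$, then each frozen value is divisible by $\varpi(u_J)$.
\end{lemma}

\begin{proof}
The polynomial is determined by its $N$ specializations $w_M=u_j+h$. Each of them is divisible by $\prod_{\alpha<M}(w_\alpha-u_j+h)$, and the quotient is admissible for the other sites. Induction on $M$ proves the first claim. A frozen value vanishes when $u_i-u_j=c$ for $i,j\in J$, which proves the second.
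\end{proof}

\begin{lemma}\label{lem:poles}
The function $\cZ\prod(1-y_jz_l)$ is a Laurent polynomial in $y,z$ and is admissible in $w$ and $w'$. At $y_jz_l=1$, the function $(1-y_jz_l)\cZ$ equals the part of $\cZ*(e_\up e'_\up+e_\dn e'_\dn)$ with the electrons $j,l$ in the right factor.
\end{lemma}

\begin{proof}
We use induction on $n$. The case $n=1$ is $\cZ=\gamma/(1-\tau)$. For $n\ge2$, the recursion expresses $(1-\tau)\cZ$ through terms with smaller $n$, which have only the allowed poles. It also gives admissibility.

For a second relation, take $y,z$ small. Then $\Delta(y)\Delta(z)\cZ$ is the matrix element, between Bethe states on the infinite line, of the operator that projects all $x<0$ on the empty state and acts as $R$ on $x\ge0$. Write the interaction as $U(n_\up n_\dn-\frac12n)$. The operator then commutes with every term of the Hamiltonian except the hopping between $x=-1$ and $x=0$, and that commutator involves at least one electron. The energies are
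\[
\mathcal E=\sum_j\bigl(iy_j^{-1}-iy_j-\tfrac12U\bigr),\qquad \mathcal E'=\sum_l\bigl(iz_l-iz_l^{-1}-\tfrac12U\bigr).
\]
So $(\mathcal E'-\mathcal E)\cZ=\beta*\tau\cZ$, where $\beta$ is a Laurent polynomial that vanishes on empty sets. This also has only the allowed poles. For $n\ge2$ the polynomial $1-\tau$ is irreducible and does not divide $\mathcal E'-\mathcal E$. Hence $\cZ$ has no pole at $\tau=1$.

Finally, $\tau$ acts trivially on the pair $j,l$ when $y_jz_l=1$. So the two sides of the residue formula satisfy the same recursion, and they agree for $n=1$.
\end{proof}

\begin{lemma}\label{lem:expl}
The function $\cN\circ\cC\circ\bar\cK$ is a polynomial, admissible in $w$ and $w'$. Its product with $\cY$ satisfies the residue formula of Lemma~\ref{lem:poles}.
\end{lemma}

\begin{proof}
Poles at coinciding ket roots, or coinciding bra roots, cancel by symmetry. Consider a pair $w_\alpha,w'_\beta$ and put $\delta=w_\alpha-w'_\beta$. Let $\varrho_\pm$ be the function of this pair alone with the values
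\[
\varrho_+=Y(w_\alpha+h)Y'(w_\alpha+h),\qquad \varrho_-=Y(w_\alpha-h)Y'(w_\alpha+h).
\]
Direct substitution in \eqref{eq:blocks} gives the following residues. At $\delta=-c$ they are $-\cN\circ\varrho_+/c$ for $\cN$ and $\varrho_+\circ\cC/c$ for $\cC$. At $\delta=0$ they are $-\cC\circ\varrho_-/c$ for $\cC$ and $\varrho_-\circ\bar\cK/c$ for $\bar\cK$. They cancel in the product, and there are no other poles.

A ket root has degree $N-1$ in $\cN$ and $\bar\cK$, and degree $N'+2m-2=N-2$ in $\cC$. Let $w_1=u_j+h$ and $w_2=u_j-h$. Then $w_1$ cannot be in $\bar\cK$ and $w_2$ cannot be in $\cN$. Either both are in $\cC$, where $\varpi$ vanishes, or $w_1$ is to the left of $w_2$, where $f$ vanishes. The bra is treated in the same way.

Suppose that $u_j=u'_l=u$. This site contributes $(w+h-u)(w'-h-u)$ to the roots of $\cN\circ\cC$, and $(w-h-u)(w'+h-u)$ to those of $\bar\cK$. Insert $\bar K\circ K=1$ between them. The first three blocks then form the expression without this site. The last two form the one-site scalar product, which is the identity on the spin. Finally, since $N-N'=2m$, the residue of $\cY$ at $y_jz_l=1$ supplies exactly the denominator of \eqref{eq:shuffle}.
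\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:half}]
Let $\Theta$ be the difference of the two sides. By induction on $n$ and the two preceding lemmas, $\Theta$ is a Laurent polynomial in $y,z$ and is admissible. By Lemma~\ref{lem:frozen} it suffices to treat its frozen values.

Scale $(y,z)\to\lambda(y,z)$, and put $d=M(N-1)+M'(N'-1)$. In each term of \eqref{eq:two}, the $n$ factors of $\gamma$ occupy distinct positions and contain two electrons each. Their coefficient, multiplied by $\Delta(y)\Delta(z)$, has degree at most $d$ in the sites and roots. So the frozen value of $\Delta(y)\Delta(z)\cZ$ is
\begin{equation}\label{eq:order}
O\bigl(\lambda^{n(n-1)-d}\bigr)\ \text{ as }\lambda\to0,\qquad O\bigl(\lambda^{d-n(n+1)}\bigr)\ \text{ as }\lambda\to\infty .
\end{equation}

On the other side, $\Delta(y)\Delta(z)\cY$ scales with the exponent $n^2-m^2-n$ at $0$ and $m^2-n^2-n$ at $\infty$. A term of $\cN\circ\cC\circ\bar\cK$ with $j$ ket roots outside $\cC$ has degree $d-m^2+j$ in the sites and roots. Here $j\le j_0=\min(M,M')$. So this side obeys \eqref{eq:order} with $d+j_0$ in place of $d$.

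Divide the frozen value of $\Delta(y)\Delta(z)\Theta$ by $\varpi(u_J)\varpi(u'_{J'})$. The quotient is a Laurent polynomial in $\lambda$. It obeys \eqref{eq:order} with $d$ replaced by $d_1=M(N-M)+M'(N'-M')+j_0$, so it vanishes if $n^2>d_1$. With $S=N-2M$ this condition reads
\[
NN'+S^2+S>\min(N,N').
\]
It holds unless $N=N'=1$ or $NN'=0$. For $N=N'=1$ the spin factor equals $1$ both for $M=0$ and for $M=1$, as required.

Let $N'=0$, so that $M'=0$ and $N=2M$. We must show that $\cZ=\varpi(w)\prod y^{-M}$. By \eqref{eq:order}, the frozen value of $\cZ/\varpi(w)$ is homogeneous of degree $-2M^2$. The first product in \eqref{eq:two} shows that it is $O(y_j^{-M})$ as any one $y_j$ tends to $0$. It is therefore a constant multiple of $\prod y^{-M}$.

To find the constant, freeze $w_i=u_{2i}+h$. Let the pairs $(y_{2i-1},y_{2i})$ tend to zero on widely separated scales, the first pair fastest. The dominant term in \eqref{eq:two} puts the $i$-th pair and the $i$-th root at $x=i-1$. To leading order, $\Delta(y)\cZ$ and $\Delta(y)\varpi(w)\prod y^{-M}$ both equal
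\[
\prod_i(y_{2i}-y_{2i-1})\,(y_{2i-1}y_{2i})^{2i-2-M}\,y_{2i}^{-2(M-i)} .
\]
So the constant is $1$. For $N=0$ the opposite sign of $e'_d$ in $\gamma$ gives the factor $(-1)^{M'}$ in $\cC$.
\end{proof}

\section{Gaussian structure of the spin factor}\label{app:wick}

\begin{proof}[Proof of Lemma~\ref{lem:wick}]
Denote the ket roots in the four blocks of \eqref{eq:T} by $A_1,B_1,B_2,A_2$, and the bra roots by the same letters with primes. Put $A=A_1\cup A_2$, $B=B_1\cup B_2$ and $q=|B|=|B'|$. We write $\simeq$ for equality up to a constant and a product over the roots in $B\cup B'$, in which each factor depends only on one root and its block. Such factors do not affect whether a function is Gaussian.

\paragraph{Outer blocks.}
Fix $B_1,B_2,B_1',B_2'$. By cyclicity of the bra, move the roots $A_2'$ to the left of all others. The sum over $A'=A_1'\sqcup A_2'$ is then \eqref{eq:slav}, with the arguments $A_1+c$ and $A_2-c$. The resulting rows have the common factor $(A-A')$. Together with the factors $f$ between the ket blocks, the remaining dependence on the splitting of $A$ is
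\[
\frac{(A_1-A_2-c)\,(A_1-B-c)}{(A_1-A_2+c)\,(A_1-B+c)}=\prod_{\alpha\in A_1}\lambda_\alpha,\qquad
\lambda_\alpha=\prod_{\beta\ne\alpha}\frac{w_\alpha-w_\beta-c}{w_\alpha-w_\beta+c}.
\]
The sum over $A=A_1\sqcup A_2$ can therefore be done row by row. The outer blocks contribute
\begin{equation}\label{eq:outer}
\simeq\ \frac{f(B,A)\,f(B',A')\,(A-A')}{\Delta(A)\tilde\Delta(A')}\,\det\mathsf N_{A,A'},\qquad
\mathsf N_{\alpha\beta}=\frac{\lambda_\alpha Y(w_\alpha+h)}{\delta(\delta+c)}-\frac{Y(w_\alpha-h)}{\delta(\delta-c)},
\end{equation}
where $\delta=w_\alpha-w'_\beta$. The matrix $\mathsf N$ does not depend on the blocks.

\paragraph{Inner blocks.}
Let $E$ consist of the points $B_1+h$ and $B_2'+h$ with charge $-1$, and the points $B_2-h$ and $B_1'-h$ with charge $+1$. Order them by their roots, with the ket roots first. The dependence of \eqref{eq:T} on $I$ is the factor $\prod_{v\in E}\pi_I(v)^{\epsilon_v}$. The supports of $\cC_1$ and $\cC_2$ require $I\cup E$ to be neutral. Hence
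\begin{equation}\label{eq:TE}
C(I)\,T(I)=\sum_E\mathfrak f(E)\,\Pf(\cM_0)_{I\cup E},
\end{equation}
where $\mathfrak f(E)$ is the remaining coefficient divided by $C(E)$.

Compare the inner blocks with $C(E)$ pair by pair. Two ket roots, or two bra roots, with difference $x$ give the ratio $(x^2-c^2)/x$, whichever blocks they are in. A ket root and a bra root always give $1/\delta$. So the inner blocks contribute
\begin{equation}\label{eq:inner}
\simeq\ \frac{\varpi(B)\,\varpi(B')}{\Delta(B)\,\Delta(B')\,(B-B')} .
\end{equation}

\paragraph{Combination.}
We have
\[
\varpi(B)f(B,A)\simeq\frac{(-1)^{\binom q2}}{(B-A)},\qquad
\frac{(A-A')}{(B-B')}=\frac{(w-w')}{(B-w')(w-B')}\simeq1,
\]
and the first relation also holds for the bra. Furthermore $\tilde\Delta(A')\simeq(-1)^{\binom q2}\Delta(A')$ and $\Delta(A)\Delta(B)(B-A)=\sgn(A,B)\Delta(w)$. Multiplying \eqref{eq:outer} and \eqref{eq:inner}, and using Jacobi's theorem on complementary minors, we find
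\[
\mathfrak f(E)\simeq(-1)^{\binom q2}\sgn(A,B)\sgn(A',B')\det\mathsf N_{A,A'}\simeq(-1)^{\binom q2}\det(\mathsf N^{-1})_{B',B} .
\]
If $\mathsf N$ is singular we take a limit. The last expression is the Pfaffian of a matrix that connects only ket points with bra points. This Pfaffian vanishes when $|B|\ne|B'|$, and also when both points of one root are chosen, since their rows are proportional. So $\mathfrak f$ is Gaussian on the set of all $4M$ points, and \eqref{eq:TE} proves the lemma.
\end{proof}

\section{Details on the Bethe roots}\label{app:roots}

In this appendix sites and roots are multiplied by $\varepsilon$. Thus $h=i$ and $u_j=2\varepsilon\sin k_j$. The original kernel is $\varepsilon^2p(\varepsilon v,\varepsilon v')$, where now $p=2\mathfrak h^{\mathsf T}G^{-1}\mathfrak h$. Let $a_n=\partial\vartheta_n/2\pi$, with Fourier transform $e^{-n|s|}$, and let $\star$ denote convolution.

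\begin{proof}[Proof of Proposition~\ref{prop:roots}]
\emph{Weights of the roots.} The spin equations say that the residues of $\mathsf y(v)=Y(v)/(Q(v+i)Q(v-i))$ at $w_\alpha\pm i$ are opposite. Since $L=2M$,
\begin{equation}\label{eq:y}
\mathsf y(v)=1-\sum_\alpha\frac{b_\alpha}{(v-w_\alpha)^2+1}.
\end{equation}
For real $w$ write $Y(w+i)/Q(w+2i)=\rho\,e^{i\chi}$ with $\rho>0$ and $\chi=\frac12(M\pi-Z_{\rm s}(w))$. Then $b_\alpha=2\rho\sin\chi/\partial Q$ at $w_\alpha$. Both $\sin\chi$ and $\partial Q$ have the sign $(-1)^{M-\alpha}$ there, so $b_\alpha>0$.

Evaluating \eqref{eq:y} at a site shows that $\sum b_\alpha/(1+w_\alpha^2)$ is bounded uniformly in $L$. So $\mathsf y$ is locally bounded in the strip $|\mathrm{Im}\,v|<1$. It has $L$ zeros in the fixed interval $[-2\varepsilon_0,2\varepsilon_0]$, and by Montel's theorem it tends to zero locally uniformly. Outside this interval $\mathsf y\ge0$, because $L$ is even. Thus $-o(1)\le\mathsf y\le1$ on $\mathbb R$.

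It follows that $\sum b_\alpha\delta_{w_\alpha}$ has uniformly bounded mass per unit interval. Any vague limit has $\pi a_1\star(\text{limit})=1$. It is therefore $dw/\pi$, since the Fourier transform of $a_1$ has no zeros.

From \eqref{eq:y} we also get, for real $w$,
\begin{equation}\label{eq:ell}
\ell(w):=\mathsf y(w+i)+\mathsf y(w-i)=\frac{2\rho\cos\chi}{Q(w)}=1+(a_1\star\mathsf y)(w).
\end{equation}
So $\ell\ge1-o(1)$ on $\mathbb R$, and $\ell\to1$ locally uniformly. At a root, $\ell(w_\alpha)=\frac12b_\alpha\,\partial Z_{\rm s}(w_\alpha)$. We conclude that $\partial Z_{\rm s}(w_\alpha)>0$, and that
\begin{equation}\label{eq:quad}
\sum_\alpha\frac{\delta_{w_\alpha}}{\partial Z_{\rm s}(w_\alpha)}\to\frac{dw}{2\pi}
\end{equation}
vaguely, with uniformly bounded mass per unit interval.

\medskip\noindent
\emph{The kernel.} Since $a_2$ is a positive definite function, $G\ge\mathrm{diag}\,\partial Z_{\rm s}(w_\alpha)>0$. Together with \eqref{eq:quad}, this bounds $p$ locally uniformly in the strip. By Vitali's theorem it suffices to prove convergence for real $v,v'$.

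The function $g(w)=\pi/\bigl(4\cosh\frac\pi2(w-v')\bigr)$ solves $g+a_2\star g=1/((w-v')^2+1)$. Put $x_\alpha=g(w_\alpha)/\partial Z_{\rm s}(w_\alpha)$. By \eqref{eq:quad}, $(Gx)_\alpha=\mathfrak h_\alpha(v')+e(w_\alpha)$, where $e\to0$ locally uniformly and $e(w)=O(1/(1+w^2))$. The Cauchy--Schwarz inequality gives $\mathfrak h(v)^{\mathsf T}G^{-1}e\to0$. Hence
\[
p(v,v')\to\frac1\pi\int\frac{g(w)\,dw}{(w-v)^2+1}=\int_0^\infty\frac{\cos s(v-v')}{1+e^{2s}}\,ds,
\]
which is \eqref{eq:plim} in the rescaled variables.

\medskip\noindent
\emph{The momenta.} Since $\partial Z_{\rm c}\ge0$, the empirical measure of the $k_j$ differs from $\partial Z_{\rm c}\,dk/2\pi L$ by a term that tends weakly to zero. Now $\partial Z_{\rm c}/L-1$ is $\cos k$ times a function of $\sin k$. So the values $\sin k_j$ have the arcsine law in the limit.

By \eqref{eq:ell}, $\cos\chi$ vanishes only at the roots. So $Z_{\rm s}(w)/2\pi+M/2$ differs by at most $1$ from the number of roots below $w$. Any vague limit $\sigma$ of $L^{-1}\sum\delta_{w_\alpha}$ therefore satisfies $\sigma+a_2\star\sigma=a_1\star(\text{limit law of the sites})$. Its Fourier transform is $J_0(2\varepsilon s)/2\cosh s$. Hence, uniformly in $k$,
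\[
\frac{\partial Z_{\rm c}(k)}L\to1+2\cos k\int_0^\infty\frac{J_0(s)\cos(s\sin k)}{1+e^{s/\varepsilon}}\,ds ,
\]
where the integral is absent if $\varepsilon\to0$.

This is the Lieb--Wu density, up to a factor $2\pi$, and it is strictly positive \cite{LW2}. Indeed, for $\cos k\ge0$ it is at least $1$ because $\sigma\ge0$. For $\cos k<0$, expanding the denominator and summing by residues gives
\[
|\cos k|\sum_{n\in\mathbb Z}\frac{(-1)^n}{\sqrt{1-(\sin k+in/\varepsilon)^2}}
=\varepsilon|\cos k|\int_{|s|>1}\frac{ds}{\sqrt{s^2-1}\,\sinh(\pi\varepsilon|s-\sin k|)}>0 .
\]
Since also $\partial^2Z_{\rm c}=O(L)$, we get $X_j(k_{j+1}-k_j)\to2\pi$ uniformly in $j$. This proves the weak convergence of $\sum\delta_{k_j}/X_j$.
\end{proof}

Finally, consider any $M=L/2$ distinct real roots that solve the spin equations at $\varepsilon=0$. Formulas \eqref{eq:y} and \eqref{eq:ell} still hold, and $\mathsf y\ge0$, so $\ell>0$. Thus $Z_{\rm s}$ takes the $M$ values listed in \eqref{eq:log} only at the $M$ roots. It runs from $-M\pi$ to $M\pi$, so it takes each value once and in increasing order. Since $\partial Z_{\rm c}=L$, the roots define a regular solution.

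\end{document}
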